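\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\mcf}{\mathcal F}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mch}{\mathcal H}
\newcommand{\mck}{\mathcal K}
\newcommand{\mcp}{\mathcal P}
\newcommand{\mcu}{\mathcal U}
\newcommand{\mcv}{\mathcal V}
\newcommand{\tM}{\widetilde M}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Logarithmic stability at any fixed frequency]{Logarithmic Stability in the Anisotropic Calder\'on Problem at Any Fixed Frequency}
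\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study Schr\"odinger operators at an arbitrary fixed frequency on a compact Riemannian manifold of dimension $n\geq3$, with no condition on the curvature, the topology or the shape of the boundary. We show that the Dirichlet-to-Neumann map determines a potential in $L^p$, $p>n$, with logarithmic stability. If the measurements are made on an open subset of the boundary, the same estimate holds away from the inaccessible part.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\geq3$ with nonempty smooth boundary, and write $\Delta_g$ for its positive Laplacian. Given a complex potential $V\in L^p(M)$, $p>n$, and a frequency $\lambda\geq0$, consider
\begin{equation}\label{eq-dir}
(\Delta_g+V-\lambda^2)u=0\ \text{ in }M,\qquad u=f\ \text{ on }\p M.
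\end{equation}
When $\lambda^2$ is not a Dirichlet eigenvalue, the Dirichlet-to-Neumann map $\Lambda_Vf=\p_\nu u$ is bounded from $H^{1/2}(\p M)$ to $H^{-1/2}(\p M)$. For a nonempty open set $\Gamma\subset\p M$, let $\|\Lambda_{V_1}-\Lambda_{V_2}\|_\Gamma$ be the supremum of $|\langle(\Lambda_{V_1}-\Lambda_{V_2})f_1,f_2\rangle|$ over $f_1,f_2$ in the unit ball of $H^{1/2}(\p M)$ with supports in $\Gamma$. We denote the dual of $H^1(M)$ by $H^{-1}(M)$. We prove the following.

\begin{theorem}\label{thm-main}
Let $(M,g)$ and $\Gamma$ be as above, and let $p>n$, $\lambda\geq0$, $A>0$. Let $\chi_0\in C^\infty(M)$ satisfy $\supp\chi_0\cap\p M\subset\Gamma$. There are $C,\alpha>0$ with the following property. If $\|V_j\|_{L^p(M)}\leq A$, if $\lambda^2$ is not a Dirichlet eigenvalue of $\Delta_g+V_j$ for $j=1,2$, and if $\|\Lambda_{V_1}-\Lambda_{V_2}\|_\Gamma\leq\delta$ with $0<\delta\leq1/2$, then
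\begin{equation}\label{eq-main}
\|\chi_0(V_1-V_2)\|_{H^{-1}(M)}\leq C|\log\delta|^{-\alpha}.
\end{equation}
In particular, $\|\Lambda_{V_1}-\Lambda_{V_2}\|_\Gamma=0$ implies $V_1=V_2$ in $M$. If $\Gamma=\p M$, one may take $\chi_0=1$.
\end{theorem}

The potentials need not agree near any part of the boundary, and the constants do not depend on the distance from $\lambda^2$ to the spectrum. By the examples of Mandache \cite{Man}, the modulus in \eqref{eq-main} is optimal apart from the value of $\alpha$, already for the Euclidean ball with full data.

Uhlmann and Wang \cite{UW} proved uniqueness for smooth compactly supported potentials on simply connected three-dimensional manifolds with non-positive curvature and strictly convex boundary, at a large frequency depending on the two potentials. Ma, Sahoo and Salo \cite{MSS} extended this to manifolds with a stably invertible ray transform; see \cite{CKSU} for the recovery of metrics. At an arbitrary frequency, uniqueness was known for Euclidean domains \cite{SU} and for classes of conformally transversally anisotropic manifolds, starting with \cite{DKSU}. OpenAI \cite{OAI} recently proved uniqueness for arbitrary smooth metrics from one boundary patch. Chen, Jiang, Liu and Tao \cite{CJLT} then treated smooth real potentials with full data. The closest result to ours is that of C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite[Corollary 1.6]{CFKU}, who proved uniqueness from one patch for bounded complex potentials on any compact manifold, also in dimension two and with a fixed magnetic potential.

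These three recent results are uniqueness theorems, and we know of no earlier stability rate on a general manifold. Logarithmic stability in Euclidean domains is due to Alessandrini \cite{Al}. Caro and Salo \cite{CS} obtained an iterated logarithm on admissible manifolds, and \cite{DKN} treats a class of separable metrics. For partial data in Euclidean domains, double logarithmic estimates hold in special configurations, see \cite{CDR}. A single logarithm is known if the inaccessible boundary is flat or spherical \cite{HW}, or if the coefficients agree near the whole boundary \cite{AK,RS}. Thus the local data estimate in Theorem \ref{thm-main} appears to be new even in the Euclidean case. The theorem also extends the uniqueness result for potentials to unbounded ones when $n\geq3$.

Several ideas in the proof appear earlier in \cite{OAI,CFKU}. These are the use of functions on a product that solve one equation in each variable, continuation from a cross, and a variable radius $t$ for which $t^{-2}g$ is negatively curved. In \cite{CFKU} the convexity of the distance is turned into an $L^2$ estimate, and a second integration by parts recovers the radial derivative; we use both devices. Those papers continue a Green kernel from exact data. We instead construct solutions on the product, through a weighted estimate in the spirit of H\"ormander's for $\bar\p$ \cite{Ho1}, and this allows us to keep track of errors. We do not use the theorems of \cite{OAI,CFKU}.

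We do not obtain a rate up to the inaccessible boundary, nor an explicit value of $\alpha$. See Remark \ref{rmk-open}.

\section{The strategy}\label{sec-stra}
Put $\ell=|\log\delta|$, which we may assume to be large. The positive constants $C,c,\alpha$ may change from line to line, but they never depend on $\delta$ or on the pair of potentials. We write $\langle u,v\rangle=\int uv$ and $\|u\|_\Omega=\|u\|_{L^2(\Omega)}$. Let $P=\Delta_g+V$ with $V$ bounded in $L^p$. Since $p>n$, multiplication by $V$ maps $H^1$ to $L^2$, and for $\Omega'\Subset\Omega$ we have the interior estimate
\begin{equation}\label{eq-int}
\|u\|_{C^1(\Omega')}\leq C(\|u\|_\Omega+\|Pu\|_{L^p(\Omega)}).
\end{equation}
Unique continuation also holds, see Lemma \ref{lm-three}.

\begin{lemma}\label{lm-inv}
Let $X$ be a compact connected Riemannian manifold with boundary, $O\subset X^\circ$ a nonempty open set, and $\|V_j\|_{L^p(X)}\leq A$, $j=1,2$. There is $W$ supported in $O$ such that both Dirichlet operators $\Delta_g+V_j+W$ are invertible. The norm $\|W\|_{L^\infty}$ and the norms of the inverses $L^2\to H^2$ are bounded in terms of $X,O,p,A$.
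\end{lemma}
\begin{proof}
The operator $\Delta_g+V_j$ is Fredholm and symmetric for $\langle\cdot,\cdot\rangle$. A basis $e_1,\dots,e_k$ of its kernel is linearly independent on $O$, so there are $x_1,\dots,x_k\in O$ with $\det(e_i(x_l))\neq0$. If $W_j\in C_0^\infty(O)$ approximates $\sum\delta_{x_l}$, the matrix $(\langle W_je_i,e_l\rangle)$ is invertible. Hence $\Delta_g+V_j+zW_j$ is invertible for small $z\neq0$. By analytic Fredholm theory, some $W=z_1W_1+z_2W_2$ works for both $j$. Weak convergence of potentials in $L^p$ implies norm convergence of the operators $H_0^1\to H^{-1}$. The ball of $L^p$ is weakly compact, so finitely many $W$ suffice for all pairs, with uniform bounds.
\end{proof}

Enlarge $M$ to a smooth manifold $\tM$ by pushing out the boundary over a compact subset of $\Gamma$, in such a way that $O=\tM^\circ\setminus M$ is nonempty and $\supp\chi_0\subset\tM^\circ$. Extend $g$ smoothly, extend $V_j-\lambda^2$ by zero, and add the function $W$ of Lemma \ref{lm-inv}. We obtain operators $P_j=\Delta_g+\mcv_j$ on $\tM$ with uniformly bounded Dirichlet inverses $G_j$. Set
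\[
q=\mcv_1-\mcv_2,\qquad \mcf=G_2-G_1=G_2qG_1=G_1qG_2.
\]
Then $q=V_1-V_2$ in $M$ and $q=0$ in $O$. For $f_1,f_2\in L^2(O)$, the functions $G_jf_j$ solve \eqref{eq-dir} in $M$ and have traces supported in $\Gamma$. Green's formula shows that $\langle\mcf f_1,f_2\rangle=\int_Mq\,(G_1f_1)(G_2f_2)$ is the pairing of these traces by $\Lambda_{V_1}-\Lambda_{V_2}$. Therefore
\begin{equation}\label{eq-data}
\|\mcf f\|_O\leq C\delta\|f\|_O,\qquad f\in L^2(O).
\end{equation}

Call a point of $\tM^\circ$ \emph{stable} if it has a neighborhood $\mcu$ such that
\begin{equation}\label{eq-stable}
|\langle q,f\rangle|\leq C\ell^{-\alpha}\|f\|_{H^1},\qquad f\in H_0^1(\mcu).
\end{equation}
By a partition of unity, Theorem \ref{thm-main} follows if every $y_0\in M\cap\tM^\circ$ is stable. Fix such a point. Diffeomorphisms act transitively on triples of distinct interior points. So there is a closed coordinate ball in $\tM^\circ$ which is centered at a point of $O$, contains $y_0$ in its interior, and misses another point of $O$. Using a decreasing function of the radius as the new radial variable, we identify a shell in this ball with $\{x\in\mathbb R^n:1\leq\rho\leq9\}$, $\rho=|x|$, in such a way that
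\[
\rho(y_0)>3,\qquad\{4\leq\rho\leq9\}\subset O.
\]
We write $S(a,b)=\{a<\rho<b\}$ and $O_0=O\setminus\{1\leq\rho\leq6\}$. The complement of $\overline{S(5/2,5)}$ in $\tM^\circ$ has two components, and both meet $O_0$. The space of $L^2$ solutions of $P_ju=0$ in $\Omega$ is denoted by $\Sol_j(\Omega)$.

The proof moves from $\rho=4$ to $\rho=3$ in finitely many steps of the following kind.

{\bf Step 1:} We fill the shell with a ball and choose a negatively curved conformal metric on it, depending on a large integer $s$. We solve the system $P_1^xU=F_1$, $P_2^yU=F_2$ on the product, with a weighted estimate that is uniform in $s$. This occupies Sections \ref{sec-model}--\ref{sec-solv}.

{\bf Step 2:} In the region already treated, $G_2qu$ depends only locally on a solution $u$ of $P_1u=0$, up to an error $e^{-\ell^\alpha}$. In Section \ref{sec-cont} we extend a weak form of this property a little further. In Section \ref{sec-green} we use it to estimate $\int qU(y,y)\,dy$.

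{\bf Step 3:} In Section \ref{sec-proof} we insert the solutions from Step 1. They approximate a given function on the diagonal up to $e^{-cs}$, and their size is $\exp(e^{Cs})$. Taking $s$ to be a small multiple of $\log\ell$ gives \eqref{eq-stable}. The same solutions restore the strong form of locality. This is why no further logarithm is lost at the next step.

\section{The conformal model}\label{sec-model}
Extend $g$ smoothly from the shell to $X=\{x\in\mathbb R^n:\rho\leq9\}$, and put $\mcv_j=0$ for $\rho<1$. Let $N=\{\rho<8\}$ and $r=\rho^2$. The only critical point of $r$ is a nondegenerate minimum. Hence there are $c_0>0$ and a large $\gamma$ such that, on $X$ and for all orthonormal $e_1,e_2$,
\begin{equation}\label{eq-gamma}
\sum_{i=1}^2\Hess r(e_i,e_i)+\gamma|\nabla r|^2\geq c_0,\qquad \dv\nabla r+\gamma|\nabla r|^2\geq c_0,\qquad c_0\gamma\geq1+\max K_g.
\end{equation}
Here $K$ denotes sectional curvature. Put $\sigma=\sigma(\rho)=e^{\gamma\rho^2}$. For $\rho_3\in[3,4]$, $t_*\in(0,1]$ and an integer $s\geq2$, define on $N$
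\[
\Sigma=\sum_{k=0}^se^{k(\sigma-\sigma(\rho_3))},\qquad t=t_*e^{-\sigma}\,\Sigma^{-4}\Big(1-\frac{\sigma}{\sigma(8)}\Big)^4,\qquad h=t^{-2}g,\qquad\mu=t^{3/4}.
\]
The function $t\leq t_*$ decreases with $\rho$. For fixed $t_*$ and $\rho_2<\rho_3$ we have, uniformly in $s$,
\begin{equation}\label{eq-size}
t\geq c\ \text{ if }\rho\leq\rho_2,\qquad\log(1/t)=4s(\sigma-\sigma(\rho_3))_++O(\log s)\ \text{ if }\rho\leq15/2.
\end{equation}

\begin{lemma}\label{lm-model}
The manifold $(N,h)$ is complete. With norms and derivatives taken in $h$, its curvature tensor $R_h$ and the function $t$ satisfy
\begin{equation}\label{eq-curv}
K_h\leq-t^2,\qquad|\nabla^jR_h|\leq C_j\mu^{2+j},\qquad|\nabla t|\leq C\mu t.
\end{equation}
There is a vector field $Y$ with
\begin{equation}\label{eq-Y}
\dv Y-|Y|^2\geq ct^2,\qquad|Y|\leq C\mu,\qquad|\nabla Y|\leq C\mu^2.
\end{equation}
Moreover, for a function $W_0$ with $|W_0|\leq C\mu^2$,
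\begin{equation}\label{eq-conf}
t^{\frac{n+2}2}P_ju=(\Delta_h+t^2\mcv_j+W_0)(t^{\frac{n-2}2}u).
\end{equation}
The constants are independent of $s$, $t_*$ and $\rho_3$.
\end{lemma}
\begin{proof}
Completeness follows from $t\leq C(8-\rho)^4$. As a function of $\sigma$, $-\log t$ is convex with derivative at least $1$. Writing $-\log t=f(r)$, we get $f'\geq\gamma$ and $f''\geq\gamma f'$. Let $\nabla^\top r$ and $\nabla^\perp r$ be the components of $\nabla_gr$ tangent and normal to the plane of a $g$-orthonormal pair $e_1,e_2$. By \eqref{eq-gamma}, the curvature of this plane is
\[
K_h=t^2\Big(K_g-f'\sum_i\Hess_gr(e_i,e_i)-f''|\nabla^\top r|_g^2-(f')^2|\nabla^\perp r|_g^2\Big)\leq-t^2.
\]
Comparing coefficients gives $\sum_{k\leq s}k^jz^k\leq j!(\sum_{k\leq s}z^k)^{j+1}$ for $z>0$. Thus $|\p_\sigma^j\Sigma|\leq j!\,\Sigma^{j+1}$. Both $\Sigma$ and $(1-\sigma/\sigma(8))^{-1}$ are at most $t^{-1/4}$, so $|\nabla_g^j\log t|_g\leq C_jt^{-j/4}$ for $j\geq1$. The standard formulas for a conformal change now give the rest of \eqref{eq-curv}, and \eqref{eq-conf}. Finally, take $Y=\eps\nabla_hr$ with $\eps$ small. Then
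\[
\dv_hY-|Y|_h^2=\eps t^2\big(\dv_g\nabla_gr+(n-2)f'|\nabla r|_g^2-\eps|\nabla r|_g^2\big)\geq ct^2,
\]
since $n\geq3$. The other bounds in \eqref{eq-Y} are immediate.
\end{proof}

\section{The distance function}\label{sec-dist}
In this section and the next we use the metric $h$ and its product metric on $N\times N$. The indices $1,2$ refer to the variables $x,y$. Put
\[
\nabla^-=(\nabla_1,-\nabla_2),\qquad L_j=\dv_j\nabla_j,\qquad L=L_1+L_2,\qquad L_-=L_1-L_2.
\]
Let $d$ be the distance, $E=d^2/2$ and $D=(1+E)^{1/2}$. Since $(N,h)$ is a Cartan--Hadamard manifold, $E$ is smooth and convex. We denote its Hessian by $E''$ and the blocks of $E''$ by $E_{jk}$. Differentiating $|\nabla_jE|^2=2E$ gives
\begin{equation}\label{eq-eik}
E''\nabla E=2\nabla E,\qquad E''\nabla^-E=0,\qquad E_{jj}\nabla_jE=\nabla_jE.
\end{equation}
In particular, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-cs}
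(\nabla E\cdot Z)^2\leq2E\,E''(Z,Z).
\end{equation}
By \eqref{eq-curv}, $1/\mu$ is uniformly Lipschitz. So for $z$ on the geodesic from $x$ to $y$,
\begin{equation}\label{eq-slow}
cD^{-4/3}\leq t(z)/t(x)\leq CD^{4/3}.
\end{equation}
On the product, $t$ and $\mu$ without an argument mean $t(x)$ and $\mu(x)$.

\begin{lemma}\label{lm-dist}
Let $\beta=L_-E$. There is an integer $m\geq3$ such that, uniformly in $s$ and $t_*$,
\begin{gather}
|E''|\leq CD^m,\qquad|E_{jj}-I|+|\nabla^3E|+|\nabla^4E|\leq C\mu^2D^m,\label{eq-E1}\\
|\beta|+|\nabla\beta|+|\nabla^2\beta|\leq C\mu^3D^m,\label{eq-E2}\\
E''(Z,Z)\geq c\kappa E\,(|Z_1^\perp|^2+|Z_2^\perp|^2),\qquad\kappa:=t^2D^{-m}.\label{eq-E3}
\end{gather}
Here $Z_j^\perp$ is the component of $Z_j$ normal to the geodesic from $x$ to $y$.
\end{lemma}
\begin{proof}
We first show that $\nabla^jE$, $j\leq5$, is bounded by a polynomial in $d$, using only $K_h\leq0$ and bounds for $R_h$ and its derivatives along the geodesic. Move $(x,y)$ along a unit speed geodesic of the product with parameter $a$, and join the two points by geodesics parametrized by $b\in[0,1]$. Let $T$ and $J_0$ be the fields $\p_b$ and $\p_a$, and put $J_k=\nabla_a^kJ_0$. The function $|J_0|$ is convex in $b$, hence at most $1$, and the Jacobi equation gives $|\nabla_bJ_0|\leq CD^2$. For $k\geq1$, $J_k$ vanishes at $b=0,1$. Differentiating the Jacobi equation shows that $\nabla_b^2J_k+R_h(J_k,T)T$ is a polynomial in $T$, the derivatives of $R_h$, and $J_i,\nabla_bJ_i$ with $i<k$. Pair this equation with $J_k$ and use $K_h\leq0$ and Poincar\'e's inequality. By induction we get polynomial bounds for $J_k$ and $\nabla_bJ_k$. Since $\p_a^jE=[\nabla_a^{j-1}T\cdot J_0]_{b=0}^{b=1}$, this bounds the symmetric part of $\nabla^jE$. The Ricci identities bound the rest.

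This proves the bound for $E''$, and also \eqref{eq-E1} and \eqref{eq-E2} when $\mu d\geq c$. If $\mu d\leq c$ with $c$ small, then $\mu$ is comparable to $\mu(x)$ along the geodesic. The same bounds for the metric $\mu(x)^2h$ give $|\nabla^jE|\leq C\mu^{j-2}$, $j=3,4,5$, at all pairs of points of the geodesic. In normal coordinates $E=|x-y|^2/2+O(|x|^4+|y|^4)$. Thus $E_{jj}=I$ and $\nabla^3E=0$ on the diagonal, and \eqref{eq-E1} follows by integration from $(x,x)$ to $(x,y)$. The function $L_1E-n$ and its gradient vanish on the diagonal. Its Hessian there depends only on $Z_1-Z_2$, so it is unchanged when $x$ and $y$ are exchanged. Hence $\beta$ vanishes to third order on the diagonal, and \eqref{eq-E2} follows from $|\nabla^3\beta|\leq C\mu^3$.

Finally, $E''(Z,Z)$ is the index form of the Jacobi field $J$ with end values $Z_1,Z_2$. By \eqref{eq-curv} and \eqref{eq-slow} it is at least $\int_0^1(|\nabla_bJ|^2+ct^2D^{-8/3}d^2|J^\perp|^2)\,db$. Since $t^2D^{-8/3}d^2\leq2$, the trace inequality on $[0,1]$ gives \eqref{eq-E3}.
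\end{proof}

\section{The weighted estimate}\label{sec-est}
Fix smooth positive monotone functions $\phi_0,\eta$ of $E$, equal to $1$ for $E\leq1$, with $\phi_0=E^{10m}$ and $\eta=E^{-2m}$ for large $E$. For $\tau\geq1$ put
\[
\phi=\tau\phi_0(E),\qquad\Theta=\tau\int_0^E\phi_0,\qquad w=e^{-\Theta}.
\]
In this section $\int$ is taken with respect to $w\,dV_h\,dV_h$. The norm $\|\cdot\|$, the inner product $(\cdot,\cdot)$ and adjoints refer to this measure. For a pair $v=(v_1,v_2)$, let $a=(v_1+v_2)/2$ and $b=(v_1-v_2)/2$. With $[u]^2=|\nabla u|^2+\phi^2D^2|u|^2$, define
\[
Q_0(v)=\|L_1^*v_1+L_2^*v_2\|^2+\|L_1v_2-L_2v_1\|^2,\qquad\mcg(v)=\int\phi\big(\eta[a]^2+\kappa[a]^2+\kappa[b]^2\big).
\]

\begin{prop}\label{prop-est}
There are $\tau$ and $c>0$ such that, for all sufficiently small $t_*$, all $s$ and all $v\in C_0^\infty(N\times N)^2$,
\[
Q_0(v)\geq c\,\mcg(v)+c\sum_{j,k}\|L_jv_k\|^2.
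\]
\end{prop}
\begin{proof}
We may take $v$ real. We write $o(\mcg)$ for any term bounded by $Ct_*^{1/4}\mcg(v)$, where $C$ may depend on $\tau$ but not on $t_*$ or $s$. Since $\mu^2/t=t^{1/2}$ and $\mu^3/t^2=t^{1/4}$, the choice of $\phi$ and $\eta$ gives
\begin{equation}\label{eq-err}
\int\Big(\mu^2D^{2m}[a]([a]+[b])+\mu^3D^{2m}([a]+[b])^2+\phi\eta\mu^2D^m[a][b]\Big)=o(\mcg).
\end{equation}

\emph{The basic identity.} Expanding the squares gives
\[
Q_0=\sum\|L_jv_k\|^2+\sum([L_k,L_j^*]v_j,v_k).
\]
We have $L_j^*=L_j-2\nabla_j\Theta\cdot\nabla_j+\theta_j$, where $\theta_j=|\nabla_j\Theta|^2-L_j\Theta$. Hence, using Bochner's formula when $j=k$,
\[
[L_k,L_j^*]u=-4\dv_k(\Theta_{kj}\nabla_ju)+2\nabla_jL_k\Theta\cdot\nabla_ju+2\nabla_k\theta_j\cdot\nabla_ku+(L_k\theta_j)u.
\]
Put $Z_j=\nabla_jv_j-v_j\nabla_j\Theta$ and $Z=(Z_1,Z_2)$. Integrate the first and third terms by parts, and use $\nabla_k\theta_j=2\Theta_{kj}\nabla_j\Theta-\nabla_kL_j\Theta$. The result is
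\begin{equation}\label{eq-id}
Q_0=\sum\|L_jv_k\|^2+\int\Big(4\Theta''(Z,Z)+4\sum_jv_j\nabla L_j\Theta\cdot Z+\sum_{j,k}c_{jk}v_jv_k\Big),
\end{equation}
where $c_{jk}=2\nabla_j\Theta\cdot\nabla_jL_k\Theta-L_k\theta_j$.

Now $|\nabla_j\Theta|^2=2E\phi^2$ and $L_j\Theta=n\phi+2E\phi'+e_j$, with $e_j=\phi(L_jE-n)$ and $e_1-e_2=\phi\beta$. By Lemma \ref{lm-dist},
\[
c_{jk}=c(E)+O(\phi^2\mu^2D^{2m}),\qquad c(E)=-2n\tau^2\ \text{ for }E\leq1,\qquad|c(E)|\leq C\phi^2.
\]
The coefficient of $b^2$ in $\sum c_{jk}v_jv_k$ is smaller:
\[
c_{11}+c_{22}-c_{12}-c_{21}=2\nabla^-\Theta\cdot\nabla(\phi\beta)+L_-(\phi\beta)=O(\phi^2\mu^3D^{2m}).
\]
The middle term in the integrand of \eqref{eq-id} equals
\[
8a(n\phi+2E\phi')'\,\nabla E\cdot Z+4a\nabla(e_1+e_2)\cdot Z+4b\nabla(\phi\beta)\cdot Z.
\]
By \eqref{eq-cs}, its first part is bounded by $\frac18\phi E''(Z,Z)+C\phi a^2\one_{E>1}$. The other two are covered by \eqref{eq-err}, since $|Z|\leq C([a]+[b])$. As $\Theta''\geq\phi E''$, we obtain
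\begin{equation}\label{eq-first}
Q_0\geq\sum\|L_jv_k\|^2+\int\Big(\tfrac{31}8\phi E''(Z,Z)-8n\tau^2a^2\one_{E\leq1}-C\phi^2a^2\one_{E>1}\Big)-o(\mcg).
\end{equation}
Until $\tau$ is chosen, the constants $C$ in front of $\one_{E>1}$ are independent of $\tau$.

\emph{Control of $a$.} Let $Z_a=\nabla a-a\nabla\Theta$. By \eqref{eq-eik},
\begin{equation}\label{eq-split}
E''(Z,Z)=E''(Z_a,Z_a)+2E''(Z_a,\nabla^-b)+E''(\nabla^-b,\nabla^-b).
\end{equation}
The form $E''$ is non-negative on $Z_a+\frac9{10}\phi a\nabla E$, so
\[
E''(Z_a,Z_a)\geq-\tfrac{18}5\phi\,a\nabla E\cdot Z_a-\tfrac{162}{25}E\phi^2a^2.
\]
For a function $f$ we have $\int fa\nabla E\cdot Z_a=-\frac12\int a^2(\dv(f\nabla E)+4E\phi f)$. Taking $f=\eta\phi^2$ gives
\begin{equation}\label{eq-aa}
\int\phi\eta E''(Z_a,Z_a)\geq\int\eta\Big(\tfrac{18}5n\phi^2+\tfrac{18}{25}E\phi^3-C\phi^2\one_{E>1}\Big)a^2-o(\mcg).
\end{equation}
For the mixed term, put
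\[
H=(\nabla_1b-E_{12}\nabla_2b,\ E_{21}\nabla_1b-\nabla_2b).
\]
Then $|E''\nabla^-b-H|\leq C\mu^2D^m|\nabla b|$, and $\nabla E\cdot H=E''(\nabla E,\nabla^-b)$ by \eqref{eq-eik}. The mixed second derivatives of $b$ cancel in $\dv H$, so $\dv H=L_-b+O(\mu^2D^m|\nabla b|)$. Since $\int\phi\eta Z_a\cdot H=-\int a\dv(\phi\eta H)$, we get from \eqref{eq-err} that
\begin{equation}\label{eq-ab}
2\int\phi\eta E''(Z_a,\nabla^-b)\geq-\int\phi\eta\Big(2|a||L_-b|+\tfrac12E''(\nabla^-b,\nabla^-b)+Ca^2\one_{E>1}\Big)-o(\mcg).
\end{equation}

In \eqref{eq-first} use $\frac{31}8\geq\frac{15}4\eta+\frac18$, and apply \eqref{eq-split}--\eqref{eq-ab} to the part containing $\eta$. Note that
\[
\sum\|L_jv_k\|^2=\|La\|^2+\|L_-a\|^2+\|Lb\|^2+\|L_-b\|^2,\qquad\tfrac{15}2\phi\eta|a||L_-b|\leq\tfrac{15}{16}|L_-b|^2+15\phi^2a^2.
\]
On $\{E\leq1\}$ the resulting coefficient of $\tau^2a^2$ is at least $\frac{27}2n-8n-15\geq\frac32$, because $n\geq3$. On $\{E>1\}$ the term $\eta E\phi^3$ dominates $C\phi^2$ if $\tau$ is large, because $\eta\phi\geq c\tau$. We fix such a $\tau$. We have proved that $Q_0\geq c\mck-o(\mcg)$, where
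\[
\mck=\sum\|L_jv_k\|^2+\int\Big(\eta\phi^3D^2a^2+\phi\eta E''(\nabla^-b,\nabla^-b)+\phi E''(Z,Z)\Big).
\]
It remains to show that $\mcg\leq C\mck+o(\mcg)$.

\emph{Control of the gradients.} For $\omega=\phi\eta$ or $\omega=\phi\kappa$ we have $|\nabla\omega|\leq C\omega$. Pairing $Lu$ with $\omega u$ gives
\begin{equation}\label{eq-ell}
\int\omega|\nabla u|^2\leq C\int\omega\phi^2D^2u^2+C\|Lu\|^2.
\end{equation}
In the same way, with a cutoff in $E$,
\begin{equation}\label{eq-ell2}
\int_{E\leq R+1}t^2[u]^2\leq C_R\int_{E\leq R+2}t^2u^2+C_R\|Lu\|^2.
\end{equation}

\emph{Control of $b$ for bounded $E$.} Let $Y=Y(x)$ be as in \eqref{eq-Y}, and put $Y'=(E_{11}Y,-E_{21}Y)$. Then $Y'\cdot\nabla u=E''((Y,0),\nabla^-u)$ for every $u$. In particular $Y'\cdot\nabla E=0$. For a compactly supported cutoff $\zeta(E)\geq0$, it follows that
\[
\int\zeta(\dv Y')b^2=-2\int\zeta b\,E''((Y,0),\nabla^-b)\leq\int\zeta\big(E_{11}(Y,Y)b^2+E''(\nabla^-b,\nabla^-b)\big).
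\]
On $\supp\zeta$ we have $\dv Y'-E_{11}(Y,Y)=\dv Y-|Y|^2+O(\mu^3)$. By \eqref{eq-Y} and \eqref{eq-ell2}, for each fixed $R$,
\begin{equation}\label{eq-hardy}
\int_{E\leq R+1}t^2([a]^2+[b]^2)\leq C_R\mck+o(\mcg).
\end{equation}

\emph{Control for large $E$.} Let $R\geq1$, and let $\zeta(E)\in[0,1]$ vanish for $E\leq R$ and equal $1$ for $E\geq R+1$. Put $\omega=\zeta\phi\kappa$, $T=\omega\nabla_1\Theta/|\nabla_1\Theta|^2$ and $u=v_1$. Integrating the $x$-divergences of $w(2(T\cdot\nabla_1u)\nabla_1u-|\nabla_1u|^2T)$ and $w\omega u^2\nabla_1\Theta$ gives
\begin{align*}
\int\omega(\nabla_1d\cdot\nabla_1u)^2&=\int\omega|\nabla_1^\perp u|^2+\int\Big(2(T\cdot\nabla_1u)L_1u+2\nabla_1T(\nabla_1u,\nabla_1u)-(\dv_1T)|\nabla_1u|^2\Big),\\
\int\omega|\nabla_1\Theta|^2u^2&=\int\Big(2\omega u\nabla_1\Theta\cdot\nabla_1u+\dv_1(\omega\nabla_1\Theta)u^2\Big).
\end{align*}
Since $\nabla_1^\perp u=Z_1^\perp$, \eqref{eq-E3} gives $\int\omega|\nabla_1^\perp u|^2\leq C\mck$. For $E\geq R+1$ we have $|T|+|\nabla_1T|\leq C\kappa D^m$ and $|\dv_1(\omega\nabla_1\Theta)|\leq C\phi^2\kappa D^m$. Also $D^{2m}/\phi\to0$ as $E\to\infty$. Treating $\{E\leq R+1\}$ by \eqref{eq-hardy}, we conclude that
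\[
\int\phi^3\kappa D^2v_1^2\leq C_R\mck+\eps_R\mcg+o(\mcg),\qquad\eps_R\to0\ \text{ as }R\to\infty.
\]
The same argument in $y$ applies to $v_2$. With \eqref{eq-ell} this yields $\mcg\leq C_R\mck+C\eps_R\mcg+o(\mcg)$. We choose $R$ large and then $t_*$ small.
\end{proof}

\section{Solvability on the product}\label{sec-solv}
From now on $dx$ and $dy$ denote the volume of $g$, while $w$ and $D$ are as above.

\begin{prop}\label{prop-solv}
One can fix $t_*$ so that the following holds for all $s$. Let $F_1,F_2\in L^2_{\rm loc}(N\times N)$ satisfy $P_1^xF_2=P_2^yF_1$. If the right side of \eqref{eq-solv} is finite, there is $U$ with $P_1^xU=F_1$, $P_2^yU=F_2$ and
\begin{equation}\label{eq-solv}
\|U\|_*^2:=\iint\frac{w\,|U|^2}{t(x)^2t(y)^2}\,dx\,dy\leq C\iint\frac{wD^6(|F_1|^2+|F_2|^2)}{t(y)^2}\,dx\,dy.
\end{equation}
The constant is independent of $s$.
\end{prop}
\begin{proof}
We keep the notation of Section \ref{sec-est}. Let $\mcp_j=-L_j+t^2\mcv_j+W_0$ act in the $j$th variable, with coefficients evaluated in that variable, and put
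\[
Q(v)=\|\mcp_1^*v_1+\mcp_2^*v_2\|^2+\|\mcp_1v_2-\mcp_2v_1\|^2.
\]
Given $\eps>0$, truncation gives $\mcv_j=\mcv_j'+\mcv_j''$ with $|\mcv_j'|\leq C_\eps$ and $\|\mcv_j''\|_{L^n(N,g)}\leq\eps$. For small $t_*$ we have $|t^2\mcv_j'+W_0|\leq C\mu^2$. By \eqref{eq-slow}, this part of the potential, applied to $v$, has squared norm at most $Ct_*\mcg$. Next, $\|t\mcv_j''\|_{L^n(N,h)}\leq\eps$. Cartan--Hadamard manifolds satisfy the Sobolev inequality $\|u\|_{L^{2n/(n-2)}}\leq C_n\|\nabla u\|_{L^2}$, see \cite{HS}. Applying it to $tw^{1/2}v$ in the $j$th variable gives $\|t^2\mcv_j''v\|^2\leq C\eps^2\mcg$. We fix $\eps$ and then $t_*$ small. By Proposition \ref{prop-est},
\begin{equation}\label{eq-Q}
\|tv\|^2\leq C\mcg(v),\qquad\mcg(v)+\sum\|L_jv_k\|^2\leq CQ(v)
\end{equation}
for all compactly supported $v\in H^2$.

We claim that $\|tv\|^2\leq CQ(v)$ whenever $\|v\|$ and $Q(v)$ are finite, the operators being applied in the sense of distributions. The system in $Q$ is elliptic, so $v\in H^2_{\rm loc}$. Let $\chi$ be a standard cutoff to the ball of radius $R$ about a fixed point of $N\times N$. The curvature is bounded, so $|\nabla\chi|+|L_j\chi|\leq C/R$. Put
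\[
v_R=\chi^7v,\qquad e_R=R^{-1}\big(\|\chi^6\nabla v\|+\|\chi^5\phi Dv\|\big).
\]
Then $Q(v_R)^{1/2}\leq Q(v)^{1/2}+Ce_R$. In the following bounds for $e_R$ the constants may depend on $s$. Since $1/\mu$ is Lipschitz, $t\geq cR^{-4/3}$ on $\supp\chi$. Therefore
\[
R^{-2}\chi^{10}\phi^2D^2=R^{-2/21}\big(R^{-8/3}\chi^{14}(\phi D)^{14/5}\big)^{5/7}\leq CR^{-2/21}(1+\chi^{14}\phi^3\kappa D^2).
\]
Integration by parts and \eqref{eq-Q} give
\[
\|\chi^6\nabla v\|^2\leq C\|\chi^5\phi Dv\|^2+C\|\chi^7Lv\|\|v\|,\qquad\|\chi^7Lv\|\leq C(Q(v_R)^{1/2}+e_R).
\]
Thus $e_R^2\leq CR^{-2/21}(\|v\|^2+Q(v_R))$. It follows that $Q(v_R)$ stays bounded and $e_R\to0$. The claim follows from \eqref{eq-Q} and Fatou's lemma.

We conclude by H\"ormander's duality argument \cite{Ho1}. Consider the maximal closed operators $\mathcal D_0u=(\mcp_1u,\mcp_2u)$ and $\mathcal D_1v=\mcp_1v_2-\mcp_2v_1$ on the weighted $L^2$ spaces. Elements of the domain of $\mathcal D_0$ are in $H^2_{\rm loc}$, and $\mcp_1,\mcp_2$ act in different variables, so $\mathcal D_1\mathcal D_0=0$. Let $\widetilde F\in\ker\mathcal D_1$. For $v$ in the domain of $\mathcal D_0^*$, let $v'$ be its projection to $\ker\mathcal D_1$. Then $\mathcal D_0^*v'=\mathcal D_0^*v$, and
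\[
|(\widetilde F,v)|=|(\widetilde F,v')|\leq\|\widetilde F/t\|\,\|tv'\|\leq C\|\widetilde F/t\|\,\|\mathcal D_0^*v\|.
\]
Hence $\mathcal D_0\widetilde U=\widetilde F$ has a solution with $\|\widetilde U\|\leq C\|\widetilde F/t\|$. With $J=(t(x)t(y))^{(n-2)/2}$, take $\widetilde F=J(t(x)^2F_1,t(y)^2F_2)$ and $U=\widetilde U/J$. The proposition follows from \eqref{eq-conf}, \eqref{eq-slow} and $dV_h=t^{-n}dx$.
\end{proof}

We record two more bounds. Balls of $h$ grow at most exponentially in volume, so \eqref{eq-slow} gives
\begin{equation}\label{eq-mass}
\int_NwD^6\,dx\leq Ct(y)^n,\qquad\int_NwD^6t(y)^{-n}\,dy\leq C.
\end{equation}
On the $g$-ball of radius $ct(y)$ about $y$ we have $w\geq c$, and $t$ is comparable to $t(y)$. So the rescaled estimate \eqref{eq-int} in $x$ gives, if $P_1^xU=F_1$,
\begin{equation}\label{eq-diag}
\int_{\rho<7}t^{n-4}|U(y,y)|^2dy\leq C\|U\|_*^2+C\int_{\rho<7}t^{n-2}\|F_1(\cdot,y)\|_{L^p}^2\,dy.
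\end{equation}

\section{Approximation and continuation}\label{sec-cont}
In the rest of the paper, $B(z,r)$ is a geodesic ball of $g$. We first recall a three balls inequality, in a form where the exponent is close to $1$.

\begin{lemma}\label{lm-three}
Let $P=\Delta_g+V$ with $\|V\|_{L^p}\leq A$. Write $B_r=B(z,r)$, and let $\varrho$ be small. For each $\vartheta\in(0,1)$ there is $\eps>0$ such that all $v\in H^2(B_{2\varrho})$ satisfy
\[
\|v\|_{B_{\varrho+\eps}}\leq C\big(\|v\|_{B_{\varrho-\eps}}+\|Pv\|_{B_{2\varrho}}\big)^{1-\vartheta}\big(\|v\|_{B_{2\varrho}}+\|Pv\|_{B_{2\varrho}}\big)^\vartheta.
\]
\end{lemma}
\begin{proof}
Let $r$ be the distance to $z$ and $\Phi(r)=e^{-\gamma'r}$, with $\gamma'$ large. The classical Carleman estimate \cite[Chapter VIII]{Ho2} states that
\[
k^3\|e^{k\Phi}v\|^2+k\|e^{k\Phi}\nabla v\|^2\leq C\|e^{k\Phi}\Delta_gv\|^2
\]
for large $k$ and $v$ supported in $\{\varrho/2<r<2\varrho\}$. The potential is absorbed, since it maps $H^1$ to $L^2$. Use a cutoff whose derivative is supported where $\varrho-3\eps<r<\varrho-2\eps$ or $3\varrho/2<r<7\varrho/4$, and optimize in $k$. We get the inequality with $\vartheta$ replaced by $(\Phi(\varrho-3\eps)-\Phi(\varrho+\eps))/(\Phi(\varrho-3\eps)-\Phi(3\varrho/2))$, which tends to $0$ with $\eps$.
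\end{proof}

The next lemma is a quantitative Runge approximation, proved by the duality argument of R\"uland and Salo \cite{RS}.

\begin{lemma}\label{lm-runge}
Let $P$ be as above on a compact manifold $X'$, with uniformly bounded Dirichlet inverse $G$. Let $\Omega_1\Subset\Omega_2\Subset(X')^\circ$, and suppose that each component of $(X')^\circ\setminus\overline{\Omega_1}$ meets an open set $O'$. There are $C,C_1$ and linear maps $R_k$, $k\geq0$, from solutions in $L^2(\Omega_2)$ to $GL^2(O')$, such that
\[
\|R_ku-u\|_{\Omega_1}\leq Ce^{-k}\|u\|_{\Omega_2},\qquad\|PR_ku\|_{O'}\leq Ce^{C_1k}\|u\|_{\Omega_2}.
\]
\end{lemma}
\begin{proof}
Let $\chi\in C_0^\infty(\Omega_2)$ equal $1$ near $\overline{\Omega_1}$. For $f\in L^2(\Omega_1)$, the function $Gf$ is a solution outside $\overline{\Omega_1}$. Chains of balls and Lemma \ref{lm-three} give $\|Gf\|_{\supp d\chi}\leq C\|Gf\|_{O'}^\vartheta\|f\|_{\Omega_1}^{1-\vartheta}$ for some $\vartheta>0$. Hence
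\[
|\langle u,f\rangle|=|\langle[P,\chi]u,Gf\rangle|\leq C\|u\|_{\Omega_2}\big(e^{-k}\|f\|_{\Omega_1}+e^{C_1k}\|Gf\|_{O'}\big).
\]
By duality, $u=u'+Gf'$ on $\Omega_1$ for some $f'\in L^2(O')$, with $e^{2k}\|u'\|^2+e^{-2C_1k}\|f'\|^2\leq C\|u\|^2_{\Omega_2}$. The pair minimizing the left side depends linearly on $u$, and we put $R_ku=Gf'$.
\end{proof}

We return to $\tM$. Define
\[
\mch_j=G_jL^2(O_0),\qquad\|u\|_{\mch_j}=\|P_ju\|_{O_0},\qquad B_1=G_2q,\qquad B_2=G_1q.
\]
Elements of $\mch_j$ solve $P_ju=0$ in $S(1,6)$. Since $B_jG_j=\mcf$, \eqref{eq-data} gives
\begin{equation}\label{eq-ext}
\|B_ju\|_O\leq Ce^{-\ell}\|u\|_{\mch_j}.
\end{equation}
Call $y\in S(3,5)$ \emph{regular} if for each small $r>0$ there are a neighborhood $\mcu$ of $y$ and constants $C,\alpha$ such that, for $j=1,2$ and all $u\in\mch_j$,
\begin{equation}\label{eq-reg}
\|B_ju\|_{\mcu}\leq C\big(k^C\|u\|_{B(y,r)}+e^{-k}\|u\|_{\mch_j}\big),\qquad1\leq k\leq\ell^\alpha.
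\end{equation}
By \eqref{eq-ext}, the points of $S(4,5)$ are regular. Fix $r_0$ so small that $B(y,4r_0)$ is a coordinate ball in $S(5/2,5)$ whenever $3\leq\rho(y)\leq4$. The following lemma is a quantitative form of continuation from a cross.

\begin{lemma}\label{lm-cross}
Suppose that $3<\rho_*\leq4$ and all points of $S(\rho_*,5)$ are regular. There are $\rho_0\in(3,\rho_*)$ and $\alpha_0\in(0,1)$ such that each $y$ with $\rho_0\leq\rho(y)\leq4$ has a neighborhood $\mcu$ with
\begin{equation}\label{eq-loc}
\|B_ju\|_{\mcu}\leq C\|u\|_{B(y,2r_0)}+Ce^{-\ell^{\alpha_0}}\|u\|_{\mch_j},\qquad u\in\mch_j.
\end{equation}
Consequently,
\begin{equation}\label{eq-loc2}
\|B_ju\|_{S(\rho_0,7)}\leq C\|u\|_{S(5/2,5)}+Ce^{-\ell^{\alpha_0}}\|u\|_{\mch_j}.
\end{equation}
\end{lemma}
\begin{proof}
By compactness it suffices to prove \eqref{eq-loc} for $\rho_*\leq\rho(y)\leq4$, with $r_0$ in place of $2r_0$. Take $R_k$ from Lemma \ref{lm-runge}, with $\Omega_1=B(y,r_0/2)$, $\Omega_2=B(y,r_0)$ and $O'=O_0$. Choose a small ball $B(z,\varrho)\subset S(\rho_*,5)$ with $y$ on its boundary and $B(z,2\varrho)\Subset\Omega_1$. Let $\eps$ be given by Lemma \ref{lm-three} for $\vartheta=1/(2C_1+2)$. A finite covering shows that \eqref{eq-reg} holds with $\mcu=B(z,\varrho-\eps)$ and with $\Omega_1$ in place of $B(y,r)$, for some $\alpha$.

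Let $K=\lfloor\ell^{\alpha/2}\rfloor$, and write $u=\sum_{k=0}^{K+1}u_k$, where
\[
u_0=R_0u,\qquad u_k=R_ku-R_{k-1}u\ \ (1\leq k\leq K),\qquad u_{K+1}=u-R_Ku.
\]
Put $A_k=\|u\|_{\Omega_2}$ for $k\leq K$, and $A_{K+1}=\|u\|_{\mch_j}$. Then $\|u_k\|_{\Omega_1}\leq Ce^{-k}A_k$ and $\|u_k\|_{\mch_j}\leq Ce^{C_1k}A_k$. Using \eqref{eq-reg} with parameter $(C_1+1)(k+1)$, and \eqref{eq-int}, we get
\[
\|B_ju_k\|_{B(z,\varrho-\eps)}+\|qu_k\|_{B(z,2\varrho)}\leq C(k+1)^Ce^{-k}A_k.
\]
Since $P_{3-j}B_ju_k=qu_k$, Lemma \ref{lm-three} gives $\|B_ju_k\|_{B(z,\varrho+\eps)}\leq C(k+1)^Ce^{-k/2}A_k$. Summing over $k$ proves \eqref{eq-loc}. The last assertion follows with \eqref{eq-ext}.
\end{proof}

\section{The Green identity}\label{sec-green}
We keep the hypothesis of Lemma \ref{lm-cross} and fix $\rho_0<\rho_1<\rho_2<\rho_3<\rho_*$. Put
\[
K=\ell^{\alpha_0/2},\qquad\Omega=S(1,15/2),\qquad\Omega_0=S(1,\rho_2).
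\]
Let $\chi\in C_0^\infty(S(3/2,7))$ equal $1$ near $\overline{S(2,6)}$.

\begin{prop}\label{prop-green}
There is a linear map $T:\Sol_1(\Omega)\to\mch_1$ with
\begin{equation}\label{eq-T}
\|Tu-u\|_{S(5/2,5)}+e^{-\ell^{\alpha_0}}\|Tu\|_{\mch_1}\leq Ce^{-K}\|u\|_\Omega
\end{equation}
and with the following property. Let $u\in\Sol_1(\Omega)$ and $\psi\in L^2(S(\rho_3,5))$. If $U\in L^2(\Omega\times\Omega)$ satisfies $P_1^xU=0$ and $P_2^yU=u(x)\psi(y)$, then
\begin{equation}\label{eq-green}
\Big|\langle B_1Tu,\psi\rangle-\int\chi^2q\,U(y,y)\,dy\Big|\leq C\|U\|_{\Omega_0\times\Omega_0}+Ce^{-K}\big(\|U\|_{\Omega\times\Omega}+\|u\|_\Omega\|\psi\|_\Omega\big).
\end{equation}
\end{prop}
\begin{proof}
First let $u_1\in\Sol_1(\Omega)$, and let $u_2\in L^2(\Omega)$ satisfy $P_2u_2=\psi$. We call a bilinear expression in $u_1,u_2$ \emph{inner} if it is bounded by $C$ times the product of their norms in $H^1(S(3/2,\rho_1))$. We call it \emph{small} if it is bounded by $Ce^{-K}$ times the product of their norms in $H^1(S(3/2,7))$.

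Write $[P_j,\chi]u_j=f_j^-+f_j^+$, with supports in $S(3/2,2)$ and $S(6,7)$ respectively, and put $u_j^\pm=G_jf_j^\pm$. Then $\chi u_1=u_1^-+u_1^+$, $u_j^+\in\mch_j$ and $u_j^-\in\Sol_j(S(2,6))$. Let $R=R_K$ be given by Lemma \ref{lm-runge} for $S(5/2,5)\Subset S(2,6)$ and $O'=O_0$. Define $Tu_1=u_1^++Ru_1^-$. This map satisfies \eqref{eq-T}. Since $\mcf=G_2qG_1$,
\[
\int\chi^2q\,u_1u_2=\langle\mcf(f_1^-+f_1^+),\,f_2^-+f_2^++\psi\rangle.
\]
The term $\langle\mcf f_1^-,f_2^-\rangle$ is inner, and $\langle\mcf f_1^+,f_2^+\rangle$ is small by \eqref{eq-data}. Also $\langle\mcf f_1^+,\psi\rangle=\langle B_1u_1^+,\psi\rangle$.

Next put
\[
v=\mcf f_1^--B_1Ru_1^-=G_2q(u_1^--Ru_1^-).
\]
By \eqref{eq-loc2}, $\|v\|_{S(\rho_0,7)}\leq C\|f_1^-\|$. Let $\zeta(\rho)$ be smooth, with $\zeta=0$ for $\rho\leq\rho_0$ and $\zeta=1$ for $\rho\geq\rho_1$. Then $P_2(\zeta\chi u_2)=[P_2,\zeta]u_2+f_2^++\psi$, and so
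\begin{align*}
\langle\mcf f_1^-,f_2^++\psi\rangle={}&\langle B_1Ru_1^-,\psi\rangle+\langle B_1Ru_1^-,f_2^+\rangle\\
&+\langle u_1^--Ru_1^-,q\zeta\chi u_2\rangle-\langle v,[P_2,\zeta]u_2\rangle.
\end{align*}
The second term on the right is small by \eqref{eq-ext}. The third is small because $q\zeta\chi$ is supported in $S(5/2,5)$. The last is inner. The remaining term $\langle\mcf f_1^+,f_2^-\rangle=\langle\mcf f_2^-,f_1^+\rangle$ is treated in the same way, with the indices exchanged and without $\psi$. Altogether,
\begin{equation}\label{eq-rank}
\langle B_1Tu_1,P_2u_2\rangle-\int\chi^2q\,u_1u_2=\beta_0(u_1,u_2)+\beta_1(u_1,u_2),
\end{equation}
where the bilinear form $\beta_0$ is inner and $\beta_1$ is small.

For a general $U$, let $(e_i)$ be an orthonormal basis of $\Sol_1(\Omega)$, and write $U=\sum e_i(x)U_i(y)$ and $u=\sum c_ie_i$. Then $P_2U_i=c_i\psi$. By \eqref{eq-int} and Bessel's inequality, $\sum(|e_i|^2+|\nabla e_i|^2)\leq C$ pointwise on $S(3/2,7)$. By Caccioppoli's inequality, $\sum\|U_i\|^2_{H^1(S(3/2,7))}\leq C(\|U\|^2+\|u\|^2\|\psi\|^2)$. Apply \eqref{eq-rank} to $e_i,U_i$ and sum. The left sides converge to the expression in \eqref{eq-green}, and the sum of the $\beta_1$ terms is bounded by its last term.

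Each partial sum $U'$ of the expansion has finite rank and solves both homogeneous equations on $\Omega_0\times\Omega_0$. Expand it again using orthonormal elements of $\Sol_1(\Omega_0)$. The same argument then bounds the corresponding sum of $\beta_0$ terms by $C\|U'\|_{\Omega_0\times\Omega_0}$. Passing to the limit proves \eqref{eq-green}.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}
Let $\rho_*\in[3,4]$ be the least number such that all points of $S(\rho_*,5)$ are regular and stable. It exists, since $S(4,5)\subset O$. Both properties are uniform in the potentials by definition, so $\rho_*$ does not depend on them. We show that $\rho_*=3$. Then $y_0$ is stable, and the theorem follows.

Suppose that $\rho_*>3$. Choose $\rho_0,\dots,\rho_3$ as in Section \ref{sec-green}, and use this $\rho_3$ in the model of Section \ref{sec-model}. The operators on $N$ and on $\tM$ agree on $\Omega$. By \eqref{eq-size}, we have $w\geq c$ on $\Omega_0\times\Omega_0$ and $w\geq\exp(-e^{Cs})$ on $\Omega\times\Omega$. Thus
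\begin{equation}\label{eq-norms}
\|U\|_{\Omega_0\times\Omega_0}\leq C\|U\|_*,\qquad\|U\|_{\Omega\times\Omega}\leq\exp(e^{Cs})\|U\|_*.
\end{equation}

\emph{Points $y_1$ with $\rho_3<\rho(y_1)\leq4$ are regular.} By symmetry it suffices to consider $j=1$. Let $r<r_0$ be so small that $B(y_1,2r)\subset\{\rho>\rho_3\}$. Let $\mcu\subset B(y_1,r/2)$ be a neighborhood of $y_1$ on which \eqref{eq-loc} holds. Take $u\in\mch_1$ and $\psi\in L^2(\mcu)$, both of norm $1$, and $k\geq2$.

Apply Lemmas \ref{lm-inv} and \ref{lm-runge} on the ball $X$, with the change of potential and the sources placed in $S(17/2,9)$. We obtain a solution $u'$ of $P_1u'=0$ on $N$ with
\[
\|u'-u\|_{B(y_1,2r_0)}\leq Ce^{-k},\qquad\|u'\|_{L^\infty(N)}\leq Ce^{C_1k}.
\]
Let $U$ be given by Proposition \ref{prop-solv} for $F_1=0$ and $F_2=u'(x)\psi(y)$. On $B(y_1,r)$ we have $t\leq e^{-cs}$ for large $s$. So if $y\in\mcu$ and $x\notin B(y_1,r)$, then $d(x,y)\geq ce^{cs}$. Consequently
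\[
\|U\|_*\leq e^{Cs}\big(\|u'\|_{B(y_1,r)}+\exp(-e^{cs})e^{C_1k}\big).
\]
Choose $s=\lceil C_2\log k\rceil$ with $C_2$ large. Then $\|U\|_*\leq Ck^C(\|u\|_{B(y_1,r)}+e^{-k})$. By \eqref{eq-diag}, a bound of the same form holds for $\int\chi^2qU(y,y)\,dy$. By \eqref{eq-norms}, $\|U\|_{\Omega\times\Omega}\leq C\exp(k^C)$. If $k\leq\ell^\alpha$ with $\alpha$ small, Proposition \ref{prop-green} therefore gives
\[
|\langle B_1Tu',\psi\rangle|\leq Ck^C\big(\|u\|_{B(y_1,r)}+e^{-k}\big).
\]
Moreover, \eqref{eq-loc} and \eqref{eq-T} give $\|B_1(u-Tu')\|_{\mcu}\leq Ce^{-k}$. Taking the supremum over $\psi$ and replacing $k$ by $2k$ proves \eqref{eq-reg}.

\emph{Points with $\rho$ close to $\rho_*$ are stable.} Choose $\rho_3<\rho_-<\rho_*<\rho_+<5$, with $\rho_\pm$ so close to $\rho_*$ that
\begin{equation}\label{eq-gap}
(n-2)(\sigma(\rho_-)-\sigma(\rho_3))>(n-4)_+(\sigma(\rho_+)-\sigma(\rho_3)).
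\end{equation}
Let $t_\pm$ be the value of $t$ at $\rho_\pm$. Take $f\in C_0^\infty(S(\rho_-,\rho_+))$ with $\|f\|_{C^2}\leq1$. Proposition \ref{prop-solv}, applied to $F_1=-\mcv_1(x)f(y)$ and $F_2=-(P_2f)(y)$, gives $U'$ such that
\[
U(x,y)=f(y)+U'(x,y)
\]
solves both homogeneous equations. Since $t\leq t_-$ on $\supp f$, \eqref{eq-mass} shows that $\|U'\|_*^2\leq Ct_-^{n-2}$. By \eqref{eq-diag}, \eqref{eq-size} and \eqref{eq-gap},
\begin{equation}\label{eq-rem}
\int_{\rho<\rho_+}|U'(y,y)|^2dy\leq Ct_-^{n-2}\,t_+^{-(n-4)_+}\leq Ce^{-cs}.
\end{equation}
We have $U=U'$ on $\Omega_0\times\Omega_0$. So \eqref{eq-norms} and Proposition \ref{prop-green} with $\psi=0$ give
\[
\Big|\langle q,f\rangle+\int\chi^2q\,U'(y,y)\,dy\Big|\leq Ce^{-cs}+Ce^{-K}\exp(e^{Cs}).
\]

Write $\chi^2=\chi_1+\chi_2$, with $\chi_1$ supported in $S(3/2,\rho_+)$ and $\chi_2$ in $S(\rho_*,7)$. The contribution of $\chi_1$ is $O(e^{-cs})$ by \eqref{eq-rem}. Applying \eqref{eq-int} to $U$ at the scale $t\geq e^{-Cs}$, in each variable, gives $\|\chi_2U'(y,y)\|_{H^1}\leq e^{Cs}$. All points of $\supp\chi_2$ are stable, so the contribution of $\chi_2$ is $O(\ell^{-\alpha}e^{Cs})$. Thus
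\[
|\langle q,f\rangle|\leq C\big(e^{-cs}+\ell^{-\alpha}e^{Cs}+\exp(e^{Cs}-\ell^{\alpha_0/2})\big).
\]
With $s=\lfloor c'\log\ell\rfloor$ and $c'$ small, we obtain $|\langle q,f\rangle|\leq C\ell^{-\alpha'}\|f\|_{C^2}$ for some $\alpha'>0$. If $f\in H^1$ is supported in a fixed compact subset of $S(\rho_-,\rho_+)$, mollification at scale $\eps$ gives
\[
|\langle q,f\rangle|\leq C(\eps+\eps^{-n-2}\ell^{-\alpha'})\|f\|_{H^1}.
\]
Taking $\eps=\ell^{-\alpha'/(n+3)}$ proves \eqref{eq-stable}.

All points of $S(\rho_-,5)$ are therefore regular and stable, which contradicts the choice of $\rho_*$. This proves \eqref{eq-main}. Uniqueness follows by letting $\delta\to0$, since $\chi_0$ can be any function in $C_0^\infty(M^\circ)$. \qed

\begin{remark}
If the potentials are also bounded in $H^a(M)$ for some $a>0$, interpolation turns \eqref{eq-main} into $\|\chi_0(V_1-V_2)\|_{L^2(M)}\leq C|\log\delta|^{-\alpha'}$. If they agree in a fixed neighborhood of $\p M\setminus\Gamma$, these estimates hold on all of $M$.
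\end{remark}

\begin{remark}\label{rmk-open}
We have not proved \eqref{eq-main} with $\chi_0=1$ when $\Gamma\neq\p M$ and the potentials differ near $\p M\setminus\Gamma$. The shell in Section \ref{sec-stra} must lie in the interior of $\tM$, and our constants are not uniform as $y_0$ approaches the inaccessible boundary. The range $n/2\leq p\leq n$ is not covered either. Finally, the constants depend on $\lambda$, and we make no claim that the stability improves as the frequency increases.
\end{remark}

\end{document}
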